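\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\bA{\mathbb{A}}
\newcommand\cS{\mathcal{S}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cX{\mathcal{X}}
\newcommand\cR{\mathcal{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cT{\mathcal{T}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Lip{\textup{\textsc{Lip}}}
\newcommand\RSW{\textup{\textsc{RSW}}}
\newcommand\ExpFat{\textup{\textsc{Exp-Fat}}}
\newcommand\Unif{\textup{\textsc{Unif}}}

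\begin{document}

\title[Crossing estimates without non-degeneracy assumptions]{Crossing estimates for the Ising model on s-embeddings without non-degeneracy assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the FK--Ising model on an s-embedding satisfies Russo--Seymour--Welsh estimates at all scales above a constant times $\delta$, as soon as the origami map is $\kappa$-Lipschitz above scale $\delta$ for some $\kappa<1$. This removes the assumption \ExpFat\ from a theorem of Mahfouf. We also prove the converse, so the Lipschitz condition characterizes the RSW property. Under the same single assumption, rough topological rectangles with free boundary conditions are crossed up to distance $O(\delta)$ from the target arcs. This extends a theorem of Chelkak and Wei. An example shows that the arcs themselves cannot be reached in general.
\end{abstract}

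\maketitle

\section{Introduction, main results and perspectives}

\subsection{General context}
The Ising model on a weighted planar graph comes with no preferred geometry. Chelkak's s-embeddings \cite{ChICM,Che20} supply one. The graph is drawn as a tiling by tangential quadrilaterals that encodes the weights, and fermionic observables become discrete holomorphic functions. One would like to read from this picture whether the model is critical, in the sense that it satisfies Russo--Seymour--Welsh (RSW) crossing estimates.

Such estimates were proved on the square lattice in \cite{DHN}, on isoradial graphs with bounded angles in \cite{ChSmi}, and on flat s-embeddings of bounded geometry in \cite{Che20}. The most general result is due to Mahfouf \cite{Mah23}. It needs two assumptions: a large-scale condition \Lip, and a lower bound \ExpFat\ on the size of the tiles, which prevents an exponential blow-up of the observables. Chelkak and Wei \cite[Remark 1.1]{CW} record that it is not known whether \ExpFat\ is necessary.

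Stronger estimates, for rough domains with unfavorable boundary conditions, were obtained on the square lattice in \cite{CDH,DMT}. On s-embeddings they were recently proved in \cite{CW} under the assumption \Unif: all edges have comparable lengths and all angles are bounded from below.

We show that \Lip\ alone gives both kinds of estimates, and that it is also necessary.

\subsection{The embedding, the model and the scale}
An \emph{s-embedding} $\cS$ is a locally finite tiling of a planar region by non-degenerate tangential quadrilaterals, called \emph{quads}, which need not be convex. Its vertices form a bipartite graph $\Lambda=G^\bullet\cup G^\circ$, and we identify them with their positions. If $\varphi_v$ denotes the half-angle at $v$ of the quad $z=(v_0^\bullet v_0^\circ v_1^\bullet v_1^\circ)$, set
\[
\tan\theta_z=\biggl(\frac{\sin\varphi_{v_0^\bullet}\sin\varphi_{v_1^\bullet}}{\sin\varphi_{v_0^\circ}\sin\varphi_{v_1^\circ}}\biggr)^{1/2},\qquad e^{-2K_z}=\tan\tfrac12\theta_z .
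\]
Spins live on the white vertices $G^\circ$. The quad $z$ carries the edge $v_0^\circ v_1^\circ$, drawn through its incenter, with coupling $K_z$. The FK--Ising model is the random-cluster model on these edges with cluster weight $2$ and parameters $1-e^{-2K_z}$. Exchanging the colors gives the dual model. We use freely the FKG inequality, the domain Markov property, monotonicity in the boundary conditions and the Edwards--Sokal coupling \cite{Gri}.

The \emph{origami map} $\cQ$ is defined on $\Lambda$, up to an additive constant, by $\cQ(v^\bullet)-\cQ(v^\circ)=|v^\bullet-v^\circ|$ for adjacent vertices.

\begin{definition}
For $\kappa<1$, the embedding satisfies $\Lip(\kappa,\delta)$ if $|\cQ(v')-\cQ(v)|\le\kappa|v'-v|$ for all vertices with $|v'-v|\ge\delta$.
\end{definition}

This condition is symmetric in the two colors, and it forces all edges to be shorter than $\delta$. The second assumption of \cite{Mah23}, $\ExpFat(\delta,\rho)$, asks that the quads of inradius less than $\delta e^{-\rho/\delta}$ form only vertex-connected components of diameter at most $\rho$. The estimates of \cite{Mah23} hold above a constant times $\rho$. We never use this assumption.

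A \emph{domain} $\Omega$ is a finite union of quads bounded by a simple cycle of $\Lambda$. We write $\phi_\Omega$ for the FK measure on its quads with free boundary conditions. A \emph{topological rectangle} $(\Omega;I,J)$ is a domain with two disjoint boundary arcs $I,J$ that begin and end at white vertices. The other two arcs are called \emph{free}. Under $\phi_\Omega^{I,J}$, the white vertices of $I$ are wired together and, separately, so are those of $J$. We set
\[
g_\Omega:=\phi^{I,J}_\Omega[I\leftrightarrow J]=\E[\sigma_I\sigma_J].
\]

\subsection{Main results}
The first theorem is \cite[Theorem 1.1]{Mah23} without \ExpFat\ and with $\rho$ replaced by $\delta$.

\begin{theorem}\label{thm:four}
For all $\kappa<1$ and $L\ge1$ there are $C,c>0$ with the following property. Let $\cR$ be a rectangle with side lengths in $[\ell,L\ell]$. Let $\cS$ cover the $\ell$-neighborhood of $\cR$ and satisfy $\Lip(\kappa,\delta)$, where $\ell\ge C\delta$. If the four arcs of $(\Omega;I,J)$ are at Hausdorff distance less than $\ell/10$ from the respective sides of $\cR$, then $g_\Omega\ge c$.
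\end{theorem}

Write $\bA(\zeta,r)=\{r<|\cdot-\,\zeta|<2r\}$. We say that $\cS$ satisfies $\RSW(p,\delta)$ if the following holds whenever $r\ge\delta$ and $\cS$ covers $B(\zeta,2r)$. Under the free FK measure on the quads contained in $\bA(\zeta,r)$, an open circuit surrounds $\zeta$ with probability at least $p$, and the same is true for the dual model.

\begin{theorem}\label{thm:iff}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\kappa<1$ there are $p,C>0$ such that $\Lip(\kappa,\delta)$ implies $\RSW(p,C\delta)$.
\item For every $p>0$ there are $\kappa<1$ and $C>0$ such that, for s-embeddings of the whole plane, $\RSW(p,\delta)$ implies $\Lip(\kappa,C\delta)$.
\end{enumerate}
\end{theorem}

Part (i) answers the question of \cite[Remark 1.1]{CW}. By part (ii), neither its hypothesis nor the order of its scale can be improved.

We turn to rough domains. For a boundary arc $I$ of $\Omega$, let $\varrho(\zeta,I)$ be the infimum of the diameters of curves joining $\zeta$ to $I$ in $\Omega$. Let $I^t$ be the set of white vertices of $\Omega$ with $\varrho(\cdot,I)\le t$.

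\begin{theorem}\label{thm:strong}
For all $\kappa<1$ and $L>0$ there are $C,c>0$ with the following property. Let $(\Omega;I,J)$ be a topological rectangle in which the extremal distance between $I$ and $J$ is at most $L$. Let $\ell$ be the infimum of the diameters of curves joining $I$ to $J$ in $\Omega$. If $\cS$ covers the $\ell$-neighborhood of $\Omega$ and satisfies $\Lip(\kappa,\delta)$, then
\[
\phi_\Omega[I^{C\delta}\leftrightarrow J^{C\delta}]\ge c .
\]
If in addition each ball of radius $\delta$ meets at most $n_0$ quads and all $\theta_z$ lie in $[\theta_0,\frac\pi2-\theta_0]$, then $\phi_\Omega[I\leftrightarrow J]\ge c(\kappa,L,n_0,\theta_0)>0$.
\end{theorem}

The same bounds then hold for all boundary conditions and for the dual model. The last assertion covers the case \Unif, and so recovers \cite[Corollary 1.3]{CW}. Under \Lip\ alone it is false.

\begin{proposition}\label{prop:example}
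For all small $\delta,\varepsilon>0$ there is an s-embedding of the plane satisfying $\Lip(\frac12,\delta)$, and a topological rectangle whose arcs are within $\delta$ of the sides of the unit square, such that $\phi_\Omega[I\leftrightarrow J]\le\varepsilon$.
\end{proposition}

\subsection{Novelties of the paper, related works and open questions}
The proofs in \cite{Che20,Mah23} pass to the limit in the Ising observable, and this is where non-degeneracy is needed. We never take such a limit. We compare the observable with a barrier, using a variant of Park's comparison principle \cite[Proposition 2.11]{Che20}. The barrier is a discrete holomorphic function that is bounded by construction.

To build it, we view the S-graph of \cite{Che20,CLR} as part of a pointed pseudo-triangulation of a convex polygon, and use the piecewise affine liftings of \cite{AABK}. Our gradient bound for these liftings is a discrete version of Rad\'o's lemma on saddle surfaces \cite{Rado}. Its proof is close to the backward random walk of \cite{CLR}. As in \cite{Mah23}, the Sto\"ilow factorization is used in the limit. The passage from Theorem \ref{thm:four} to circuits follows \cite{DGP,Che20}. Theorem \ref{thm:iff} has a counterpart for random walks on Tutte embeddings in \cite{BCLR}.

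Theorem \ref{thm:strong} uses the induction over scales of Duminil-Copin, Manolescu and Tassion \cite{DMT}, as does \cite{CW}. The new input is the first moment estimate. We derive it from the Pfaffian formula for boundary spins \cite{GBK}, with no special cuts and no complex analysis.

Our constants come from a compactness argument and are not explicit. We do not address the convergence of crossing probabilities under \Lip\ alone.

\section{Definitions and reminders on s-embeddings}\label{sec:def}

We refer to \cite[Section 2]{Che20} and \cite[Section 2]{Mah23} for the formalism recalled here.

\subsection{The propagation equation}
The edges of $\Lambda$ are called \emph{corners}. The corner graph has a double cover that branches around every vertex and every quad. A \emph{solution} on a set of quads is a function $X$ on this cover that takes opposite values on the two sheets and satisfies
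\begin{equation}\label{eq:prop}
X(c_{pq})=X(c_{p,1-q})\cos\theta_z+X(c_{1-p,q})\sin\theta_z
\end{equation}
in each of these quads. Here $c_{pq}=(v_p^\bullet v_q^\circ)$, and the lifts on the right are the neighbors of the lift on the left. A real solution has a primitive $H_X$, defined up to a constant by
\[
H_X(v^\bullet)-H_X(v^\circ)=X(c)^2\quad\text{for }c=(v^\bullet v^\circ).
\]
We say that $X$ \emph{changes sign at $v$ in $z$} if $X(c)X(c')\le0$ for neighboring lifts of the two corners of $z$ at $v$. If $X$ branches around $v$, it changes sign at $v$ in at least one quad.

\subsection{Coordinates and primitives}
The embedding is given by a complex solution $\cX=Y_1+iY_2$, with $v^\bullet-v^\circ=\cX(c)^2$. The incenter splits each quad into four triangles. The map $\cQ$ extends continuously to them, its gradient on each being the unit vector along the edge of $\Lambda$ from white to black. Thus $|\nabla\cQ|=1$ almost everywhere. For $\zeta$ in the plane, set
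\begin{equation}\label{eq:xyw}
x=\tfrac12(\cQ+\Re\zeta),\qquad y=\tfrac12\Im\zeta,\qquad w=\tfrac12(\cQ-\Re\zeta).
\end{equation}
The increments of $x,y,w$ along a corner are $Y_1^2$, $Y_1Y_2$ and $Y_2^2$.

On each quad, a real solution can be written $Z=F_1Y_1+F_2Y_2$ with real constants $F_1,F_2$. The piecewise constant forms
\begin{equation}\label{eq:forms}
\begin{gathered}
du=F_1dx+F_2dy,\qquad du^*=F_1dy+F_2dw,\\
dH_Z=F_1^2dx+2F_1F_2dy+F_2^2dw
\end{gathered}
\end{equation}
have integrals $ZY_1$, $ZY_2$ and $Z^2$ along a corner, from whichever side they are computed. So they are closed, and they define piecewise affine functions on simply connected sets. Put $F=F_1+iF_2$ and identify $\C$ with $\R^2$. From \eqref{eq:xyw},
\begin{equation}\label{eq:jac}
\Jac(u,u^*)=\tfrac14\bigl(|F|^2+\nabla\cQ\cdot F^2\bigr),\qquad \nabla H_Z=\tfrac12\bigl(|F|^2\nabla\cQ+F^2\bigr).
\end{equation}
Since $|\nabla\cQ|\le1$, we get
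\begin{equation}\label{eq:key}
\Jac(u,u^*)\ge0,\qquad |\nabla H_Z|^2\le2|F|^2\Jac(u,u^*).
\end{equation}

\subsection{The observable}\label{sub:obs}
Given $(\Omega;I,J)$, contract the white vertices of $I$ to one vertex, and those of $J$ to another. The black vertices of the free arcs then form the outer face. The Kadanoff--Ceva correlator
\[
X(c)=\E[\sigma_{v^\circ(c)}\mu_{v^\bullet(c)}\sigma_I\mu_{\mathrm{out}}]
\]
is a real solution on the quads of $\Omega$, and it branches around every inner face. It equals $\pm1$ at the corner between $I$ and the outer face, and $\pm g_\Omega$ at the corner between $J$ and the outer face. Together with the maximum principle \cite[Proposition 2.11]{Che20}, this gives, for a suitable additive constant:
\begin{enumerate}[label=(X\arabic*)]
\item $X$ changes sign, in some quad of $\Omega$, at each black vertex of $\Omega$ that is not on a free arc;
\item $H_X=0$ on $I\cap G^\circ$, $H_X=1-g_\Omega^2$ on $J\cap G^\circ$, and $H_X\le1$ at all vertices of $\Omega$.
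\end{enumerate}

\section{Construction of a barrier}\label{sec:barrier}

Fix $\lambda\ge1$ and $U=[-\lambda-1.3,\,0.3]\times[-0.3,\,0.3]$. In this section $(\cS_n)$ is a sequence of s-embeddings covering $U$, with edges of length at most $\delta_n\to0$. We assume that no edge is horizontal, so that $Y_1$ never vanishes. We also assume that $\cQ_n\to\vartheta$ uniformly on $U$, where $\vartheta(0)=0$ and
\[
\text{either (A) $\vartheta$ is $\kappa$-Lipschitz with $\kappa<1$,}\qquad\text{or (B) $\vartheta(\zeta)=\Re\zeta$.}
\]
Let $x_n,y_n,w_n$ be the functions \eqref{eq:xyw} for $\cS_n$, and let $x,y,w$ be their limits. In both cases $\Phi=(x,y)$ is an orientation-preserving bi-Lipschitz map.

Write $\Phi(-\lambda-1)=(-b,0)$. For $a>0$, let $P$ be the convex kite with vertices
\[
O=(0,0),\qquad A_\pm=(-b,\pm ab),\qquad E=\Phi(-\lambda-1.1).
\]
We call $[O,A_\pm]$ its \emph{front} sides and $[A_\pm,E]$ its \emph{back} sides. We take $a$ so small that $P\subset\Phi(\operatorname{int}U)$.

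\begin{proposition}\label{prop:barrier}
Along a subsequence, there is a Lipschitz function $h$ on $P$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each compact set $P'\subset\operatorname{int}P$ and all large $n$, there is a nowhere vanishing real solution $Z_n$ on the quads meeting $\Phi^{-1}(P')$, such that $H_{Z_n}\to h\circ\Phi$ uniformly on $\Phi^{-1}(P')$.
\item $h\ge0$ on the front sides.
\item $h<0$ at interior points of $P$ arbitrarily close to $O$.
\end{enumerate}
In case \textup{(B)}, $h=(\lambda+1.1)^{-2}(x+2|y|/a)$.
\end{proposition}

\subsection{Darts}
A \emph{dart} is a simple quadrilateral with one angle larger than $\pi$. A plane straight-line graph is \emph{pointed} if each vertex has an incident angle larger than $\pi$. The image of $\Lambda$ under $(x_n,y_n)$, drawn with straight edges, is an S-graph in the sense of \cite{Che20}. We check the property that we need.

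\begin{lemma}\label{lem:darts}
The image of each quad is a dart. For large $n$, those darts that come from quads in $U$ and lie in $\operatorname{int}P$ are faces of a pointed plane graph formed by their edges.
\end{lemma}

\begin{proof}
Write $\cX(c)=\pm|\cX(c)|e^{i\alpha}$ with $|\alpha|<\frac\pi2$. The corner $c$ has direction $e^{2i\alpha}$, and its image $Y_1(c)\cX(c)$ has direction $e^{i\alpha}$. So an angle $2\varphi$ of a quad becomes $\varphi+\pi$ if $\alpha$ jumps inside that angle, and $\varphi$ otherwise.

Around a vertex, and also around a quad, $\alpha$ turns monotonically modulo $\pi$ and the half-angles sum to $\pi$. Hence there is exactly one jump. The image of a quad therefore has angle sum $2\pi$ and exactly one angle above $\pi$, so it is a positively oriented dart. Likewise, the image angles at a vertex sum to $2\pi$ and one of them exceeds $\pi$.

Map each quad homeomorphically onto its dart, linearly on the edges. This gives an orientation-preserving local homeomorphism that is uniformly close to $\Phi$. For large $n$ it has degree one at each point of $P$, so each such point has exactly one preimage in $U$.
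\end{proof}

\subsection{Lipschitz liftings}
The point of the next lemma is that the bound does not depend on the darts, however thin they are. Let $\tau_\pm=(-1,\pm a)$.

\begin{lemma}\label{lem:lift}
Let a finite pointed plane graph lie in $\operatorname{int}P$. There is a function $u:P\to[0,1]$, with Lipschitz constant at most $C(P)$, such that:
\begin{itemize}
\item $u$ is affine on each face of the graph that is a dart;
\item $u$ is affine on each side of $P$, with $u(O)=u(A_\pm)=0$ and $u(E)=1$;
\item $u$ is nondecreasing in the directions $\tau_+$ and $\tau_-$.
\end{itemize}
\end{lemma}

\begin{proof}
The conclusion passes to limits, so we may perturb the vertices into general position. Add the vertices and sides of $P$. Then add edges for as long as the graph stays plane and pointed. By \cite[Lemma 2.1]{RSS}, the result is a pointed pseudo-triangulation of $P$: every bounded face is a simple polygon with exactly three convex angles. The darts are still faces, because the diagonal of a dart would destroy pointedness.

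\emph{Step 1: existence.} Each interior vertex $v$ has its reflex angle in exactly one face. It lies strictly inside the triangle spanned by the three convex vertices of that face. We require $u(v)$ to be the corresponding barycentric average of their values.

A solution of this linear system attains its maximum at a vertex of $P$, as one sees by taking an extreme point of the set of maximizers. So the system has a unique solution with the prescribed values at $O,A_\pm,E$. It takes values in $[0,1]$ and extends affinely to every face.

Affine functions also solve the system. At each vertex $q$ of $P$, we can bound the four boundary values from above and from below by affine functions that agree with $u$ at $q$. Hence
\begin{equation}\label{eq:slope}
|u-u(q)|\le C(P)\,|\cdot-\,q|\quad\text{on }P.
\end{equation}

\emph{Step 2: a maximum principle for slopes.} Let $e$ be a direction parallel to no edge. We claim that the maximum of $\partial_eu$ over the faces is attained on a face that contains the direction $e$ or $-e$ at a vertex of $P$.

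Reduce every angle modulo $\pi$, and view it as an interval of unoriented directions. The reduced angles of a face sum to $\pi$ and cover each generic direction once. The same holds for the reduced angles at an interior vertex. So each face $T$ has exactly one vertex $v(T)$ at which its reduced angle contains $e$. Each interior vertex is $v(T)$ for exactly one $T$.

At an interior vertex $v$, let the edges make angles $\psi_1,\dots,\psi_k$ with $e$, in counterclockwise order. Let $s_j$ be the value of $\partial_eu$ between the edges $j$ and $j+1$. By continuity of $u$, the derivative orthogonal to $e$ jumps by $(s_{j-1}-s_j)\cot\psi_j$ across the edge $j$. These jumps sum to zero, so
\[
\sum_j s_j(\cot\psi_j-\cot\psi_{j+1})=0 .
\]
The coefficients sum to zero. All are positive, except that of the face $T$ with $v(T)=v$. Thus the slope on $T$ is a convex combination, with positive weights, of the slopes on the other faces at $v$.

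Let $\mathcal U$ be the set of faces of maximal slope. Suppose that $v(T)$ is interior for all $T\in\mathcal U$. These are $|\mathcal U|$ distinct vertices, and all faces incident to them belong to $\mathcal U$. The reduced angles at these vertices sum to $\pi|\mathcal U|$, which is also the sum of all reduced angles of the faces in $\mathcal U$. So every vertex of a face in $\mathcal U$ is one of them. The union of these closed faces then has no extreme point, which is absurd. This proves the claim. Replacing $e$ by $-e$ gives the same statement for the minimum.

\emph{Step 3: conclusion.} The claim and \eqref{eq:slope} give the Lipschitz bound. Now take a generic $e=(-1,t)$ with $|t|<a$. At $O$ and $A_\pm$, the direction $-e$ points out of $P$ and $u$ is minimal. At $E$, the direction $e$ points out of $P$ and $u$ is maximal. So $\partial_eu\ge0$ on every face that contains $\pm e$ at a vertex of $P$, and hence everywhere. Finally, let $t\to\pm a$.
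\end{proof}

\subsection{Passing to the limit}
Apply Lemma \ref{lem:lift} to the graph of Lemma \ref{lem:darts}. Let $(F_1,F_2)$ be the gradient of the lifting on a dart, and set $Z_n=F_1Y_1+F_2Y_2$ on the corresponding quad. The increment of the lifting along a corner $c$ is $Y_1(c)Z_n(c)$, and $Y_1(c)\ne0$. So the two quads adjacent to $c$ give the same value of $Z_n(c)$. Thus $Z_n$ is a real solution with $|F|\le C(P)$. Adding a small generic multiple of $Y_1$ makes it nowhere vanishing, and does not affect the limits below.

Let $u_n,u_n^*$ and $h_n=H_{Z_n}$ be the primitives \eqref{eq:forms}. Their gradients are uniformly bounded. Along a subsequence, and with suitable additive constants, they converge locally uniformly on $\Phi^{-1}(\operatorname{int}P)$ to functions $u,u^*,h$. Through $\Phi$, we regard these and $w$ as Lipschitz functions on $P$, and we normalize $h(O)=0$. This proves part (i) of Proposition \ref{prop:barrier}.

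The function $u$ is also the limit of the liftings, so it has the boundary values and monotonicity of Lemma \ref{lem:lift}. Define $f=f_1+if_2\in L^\infty$ by $du=f_1dx+f_2dy$. Then
\begin{equation}\label{eq:cone}
\partial_{\tau_\pm}u=-f_1\pm af_2\ge0 .
\end{equation}

\begin{lemma}\label{lem:limit}
Almost everywhere,
\[
du^*=f_1dy+f_2dw,\qquad dh=f_1^2dx+2f_1f_2dy+f_2^2dw=f_1du+f_2du^* .
\]
\end{lemma}

\begin{proof}
We work in the $\zeta$-plane. For $\gamma\in\R^2$, the primitives of the solution $Z_n-\gamma_1Y_1-\gamma_2Y_2$ converge to
\begin{gather*}
u^\gamma=u-\gamma_1x-\gamma_2y,\qquad u^{*\gamma}=u^*-\gamma_1y-\gamma_2w,\\
h^\gamma=h-2\gamma_1u-2\gamma_2u^*+\gamma_1^2x+2\gamma_1\gamma_2y+\gamma_2^2w .
\end{gather*}
Jacobians of uniformly Lipschitz, uniformly convergent maps converge weakly, and $L^2$ norms are weakly lower semicontinuous. So \eqref{eq:key} gives
\begin{equation}\label{eq:keylimit}
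0\le|\nabla h^\gamma|^2\le2(C(P)+|\gamma|)^2\Jac(u^\gamma,u^{*\gamma})
\end{equation}
almost everywhere. This holds for all rational $\gamma$ simultaneously, and hence for all $\gamma$.

Fix a point where \eqref{eq:keylimit} holds and $dx\wedge dy\ne0$. Put $\omega=du^*-f_1dy-f_2dw$. For $\gamma=f-t$,
\[
du^\gamma\wedge du^{*\gamma}=(t_1dx+t_2dy)\wedge\omega+O(|t|^2).
\]
The left side is nonnegative for all $t$, so $\omega=0$. For $t=0$ it vanishes, so $dh^\gamma=0$ at $\gamma=f$. This is the formula for $dh$.
\end{proof}

\subsection{The sign of the barrier}
\begin{proof}[Proof of Proposition \ref{prop:barrier}, parts (ii) and (iii)]
Since $\vartheta$ is $1$-Lipschitz, \eqref{eq:xyw} gives $dx\,dw\le dy^2$ on every tangent vector. In particular $\partial_{\tau_\pm}w\ge-a^2$. By Lemma \ref{lem:limit} and \eqref{eq:cone},
\[
\partial_{\tau_\pm}h\ \ge\ -f_1^2\pm2af_1f_2-a^2f_2^2\ =\ -(\partial_{\tau_\pm}u)^2\ \ge\ -C\,\partial_{\tau_\pm}u .
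\]
So $h+Cu$ is nondecreasing along almost every segment of direction $\tau_\pm$ in $P$, and by continuity along every such segment. On the front sides $u=0$, and (ii) follows.

\emph{Case \textup{(B)}.} Here $w=0$, so $du^*=f_1dy$ and $f_1$ depends only on $y$. Hence $u$ is affine on each horizontal chord of $P$. Its boundary values force $u=-(x+|y|/a)/(\lambda+1.1)$. Lemma \ref{lem:limit} now gives the stated formula for $h$, and (iii) follows.

\emph{Case \textup{(A)}.} Let $\Psi=u+iu^*$. By Lemma \ref{lem:limit}, the first formula of \eqref{eq:jac} holds with $f$ and $\vartheta$ in place of $F$ and $\cQ$. So in the $\zeta$-plane $\Jac\Psi\ge\frac14(1-\kappa)|f|^2$, while $|D\Psi|\le2|f|$. Thus $\Psi$ is quasiregular. It is not constant, so $f\neq0$ almost everywhere.

We use the Sto\"ilow factorization \cite[Section 5.5]{AIM} and Carath\'eodory's theorem. They give $\Psi=\Xi\circ\chi$, where $\chi$ is a homeomorphism from $P$ onto the closed unit disc, quasiconformal inside, and $\Xi$ is holomorphic inside and continuous up to the boundary. The function $\Re\Xi$ is positive in the disc and vanishes on an arc around $\chi(O)$. By Schwarz reflection and Hopf's lemma, $\Xi'(\chi(O))\ne0$. So $\Psi$ maps a neighborhood of $O$ in $P$ homeomorphically onto a half-disc
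\[
D=\{\xi:\ \Re\xi\ge0,\ |\xi-\Psi(O)|<\varepsilon\}.
\]

The function $\hat h=h\circ\Psi^{-1}$ is continuous on $D$ and locally $W^{1,2}$ inside. Since $dh=f_1du+f_2du^*$, its gradient is $f\circ\Psi^{-1}$. By \eqref{eq:cone}, $\hat h$ is nonincreasing in the two directions $1\pm ia$. For small $t>0$, consider the rhombus with vertices $\Psi(O)$, $\Psi(O)+t(1\pm ia)$ and $\Psi(O)+2t$. On it,
\[
0=\hat h(\Psi(O))\ \ge\ \hat h\ \ge\ \hat h(\Psi(O)+2t).
\]
The function $\hat h$ is not constant there, because $f\ne0$ almost everywhere. Hence $\hat h(\Psi(O)+2t)<0$, which proves (iii).
\end{proof}

\section{Proofs of Theorems \ref{thm:four} and \ref{thm:iff}}

\subsection{Comparison with a barrier}

\begin{lemma}\label{lem:local}
Let $X,Z$ be real solutions on a quad, with $Z$ nowhere zero, and let $D=H_X-H_Z$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $Z$ changes sign at $v_0^\circ$, then $H_Z(v_1^\circ)<H_Z(v_0^\circ)$. If moreover $v_0^\circ$ maximizes $D$ over the four vertices, then so does $v_1^\circ$.
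\item If $X$ changes sign at $v_0^\bullet$, and $v_0^\bullet$ maximizes $D$ over the four vertices, then so does $v_0^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $s,t$ be the values of $X$ at neighboring lifts of the two corners at $v_0^\circ$, and let $s',t'$ be those of $Z$. By \eqref{eq:prop},
\[
H_X(v_1^\circ)-H_X(v_0^\circ)=\frac{\sin\theta}{\cos^2\theta}\bigl(2st-(s^2+t^2)\sin\theta\bigr),
\]
and similarly for $Z$. As $s't'<0$, the first claim follows. If $v_0^\circ$ maximizes $D$, comparison with the black vertices gives $s^2\le s'^2$ and $t^2\le t'^2$. Then $st\ge s't'$, and so $D(v_1^\circ)\ge D(v_0^\circ)$.

(ii) With the same notation at $v_0^\bullet$,
\[
H_X(v_1^\bullet)-H_X(v_0^\bullet)=\frac{\cos\theta}{\sin^2\theta}\bigl((s^2+t^2)\cos\theta-2st\bigr).
\]
Maximality gives $s^2\ge s'^2$ and $t^2\ge t'^2$, so $st=-|st|\le s't'$. Therefore $D(v_1^\bullet)>D(v_0^\bullet)$ unless $s^2=s'^2$ and $t^2=t'^2$. These equalities must then hold, and they give $D(v_0^\circ)=D(v_0^\bullet)$.
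\end{proof}

In the next lemma, \emph{left} and \emph{right} refer to the vertical line $V=\{\Re\zeta=-1\}$.

\begin{lemma}\label{lem:comparison}
Suppose that all edges have length at most $\delta$. Let $(\Omega;I,J)$ have $I$ on the left and $J$ on the right, both at distance more than $2\delta$ from $V$. Let $W$ be a compact set that avoids the free arcs, and whose points within $2\delta$ of $V$ lie in $\Omega$. Let $Z$ be a nowhere vanishing real solution on the quads meeting $W$, with a primitive $H_Z$ such that:
\begin{itemize}
\item $H_Z\ge0$ on $W$;
\item $H_Z\ge1$ at each vertex of $W$ within $2\delta$ of $\partial W$, unless that vertex is on the left and outside $\Omega$.
\end{itemize}
Then $1-g_\Omega^2\le H_Z(v)$ for every white vertex $v\in W\setminus\Omega$ on the right.
\end{lemma}

\begin{proof}
Let $\mathcal V$ consist of the vertices of $W\cap\Omega$ and the white vertices of $W\setminus\Omega$ on the right. Take $X$ from Section \ref{sub:obs}, and extend $H_X$ to the latter vertices by the constant $1-g_\Omega^2$. Suppose that $D=H_X-H_Z$ has a positive maximum on $\mathcal V$. Among the maximizers, choose $v$ with the smallest value of $H_Z$.

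By (X2), $H_Z(v)<1$. So $v$ is more than $2\delta$ away from $\partial W$, and all quads at $v$ lie in $W$. Also, $v$ is not a white vertex of $I$, where $H_X=0\le H_Z$.

If $v$ is black, then (X1) and Lemma \ref{lem:local}(ii) give a white neighbor that is also a maximizer. This neighbor has a smaller value of $H_Z$, a contradiction.

If $v$ is white, take a quad $z$ in which $Z$ changes sign at $v$. The opposite vertex $v'$ of $z$ satisfies $H_Z(v')<H_Z(v)$. If $z\subset\Omega$, then $v'$ is a maximizer by Lemma \ref{lem:local}(i), a contradiction. Otherwise $v$ lies on $J$, or outside $\Omega$ on the right. In both cases it is more than $2\delta$ away from $V$. So $v'$ is on the right too, and it lies on $J$ or outside $\Omega$. Then $H_X(v')=H_X(v)$ and $D(v')>D(v)$, again a contradiction.

Hence $D\le0$ on $\mathcal V$, which gives the claim.
\end{proof}

\begin{proposition}\label{prop:liminf}
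Let $(\cS_n)$ be as in Section \ref{sec:barrier}, and let $B>0$. Let $(\Omega_n;I_n,J_n)$ approximate $[-\lambda-\frac12,-\frac12]\times[-B,B]$, arc by arc, within $\eta=\min(\frac B4,\frac18)$, with $I_n$ on the left. Then $\limsup g_{\Omega_n}>0$. In case \textup{(B)}, $\limsup g_{\Omega_n}\ge c(\lambda)>0$, independently of $B$.
\end{proposition}

\begin{proof}
Choose $a$ so small that $\Phi^{-1}(P)$ lies within $\eta$ of the real axis, and the preimages of the back sides lie in $\{\Re\zeta<-\lambda-0.9\}$. Pass to the subsequence of Proposition \ref{prop:barrier}. Choose $q\in\operatorname{int}P$ with $|\Phi^{-1}(q)|<0.1$ and $h(q)=-3m<0$, and let $M=\max_P|h|$.

Let $P'\subset\operatorname{int}P$ be a slightly shrunken copy of $P$ that contains $q$ in its interior, such that $h>-m$ on its front sides. Put $W=\Phi^{-1}(P')$. The function
\[
1+\frac{H_{Z_n}+2m}{2M}
\]
is a primitive for the solution $Z_n/\sqrt{2M}$. For large $n$ it is nonnegative on $W$, and at least $1$ near the front sides of $W$. The back sides of $W$ are on the left and outside $\Omega_n$, while $\Phi^{-1}(q)$ is on the right and outside $\Omega_n$. Lemma \ref{lem:comparison}, applied at white vertices tending to $\Phi^{-1}(q)$, gives $\liminf g_{\Omega_n}^2\ge m/(2M)$ along the subsequence.

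In case (B), take $q=(-0.05,0)$. The formula for $h$ shows that $m$ and $M$ do not depend on $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Suppose the theorem fails. Then there are counterexamples with $\ell=1$, $\delta_n\to0$ and $g_{\Omega_n}\to0$. Move the rectangles to $[-\lambda_n-\frac12,-\frac12]\times[-B_n,B_n]$, with the wired sides vertical. Rotate each embedding by a tiny angle so that no edge is horizontal. Along a subsequence, $\lambda_n\to\lambda\ge1$, $B_n\to B\ge\frac12$, and $\cQ_n-\cQ_n(0)$ converges on $U$ to a $\kappa$-Lipschitz function. This is case (A), and it contradicts Proposition \ref{prop:liminf}.
\end{proof}

\subsection{From \texorpdfstring{\Lip}{Lip} to circuits}
\begin{proof}[Proof of Theorem \ref{thm:iff}(i)]
We include the standard argument; compare \cite[Proposition 2.10]{DGP} and \cite[Section 5.6]{Che20}. Take $\zeta=0$, $r=1$ and $\delta$ small. Let $(\Omega;I,J)$ approximate $[-1.4,1.4]\times[1.1,1.2]$ within $O(\delta)$, with the short sides wired. Let $\cA$ be the event that an open path in $\Omega$ crosses the strip $|\Re\zeta|\le1.25$. By Theorem \ref{thm:four}, $\phi_\Omega^{I,J}[\cA]\ge c$.

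Cut off two caps from $\Omega$ along paths of $\Lambda$ near the lines $\Re\zeta=\pm1.3$. Given the configuration outside a cap, the law inside is dominated by the measure with the two vertical arcs of the cap wired together. The dual of this measure has the two horizontal arcs wired separately. By Theorem \ref{thm:four} for the dual model, a dual path joins these arcs with conditional probability at least $c$.

So with probability at least $c^3$, the event $\cA$ occurs and both caps are crossed by dual paths. Condition on the two outermost such paths. The measure between them is free, so it is dominated by $\phi_\Omega$. Hence $\phi_\Omega[\cA]\ge c^3$.

The four rotations of $\Omega$ by right angles can be approximated in the same way inside $\bA(0,1)$, and the four crossings together contain a circuit. By FKG, it exists with probability at least $c^{12}$. The dual model is treated identically.
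\end{proof}

\subsection{From circuits to \texorpdfstring{\Lip}{Lip}}
\begin{proof}[Proof of Theorem \ref{thm:iff}(ii)]
Under $\RSW(p,\delta)$, every edge has length at most $4\delta$. Indeed, a longer edge would block all circuits in the annulus of inner radius $\delta$ around its midpoint.

Suppose the claim fails for some $p$. After similarities, we get embeddings that satisfy $\RSW(p,\delta_n)$ with $\delta_n\to0$, and $\cQ_n(0)=0$, $\cQ_n(1)\to1$. A subsequential limit $\vartheta$ of $\cQ_n$ is $1$-Lipschitz, so $1-|\zeta-1|\le\vartheta(\zeta)\le|\zeta|$. This gives $\vartheta(\zeta)=\Re\zeta+O((\Im\zeta)^2)$ near $\zeta=\frac12$. Zoom in at this point slowly enough, and rotate by tiny angles. We obtain a new sequence that satisfies $\RSW(p,\delta_n)$ with $\delta_n\to0$ and is in case (B), with $\lambda=1$.

Fix a small $B>0$. Let $\Omega_n$ approximate $[-\frac32,-\frac12]\times[-B,B]$ within $O(\delta_n)$, with the short sides wired. By Proposition \ref{prop:liminf}, $\limsup g_{\Omega_n}\ge c$, where $c$ does not depend on $B$.

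On the other hand, we can center at least $1/(20B)$ disjoint annuli of inner radius $2B$ on the axis of the rectangle, away from its ends. Count the quads outside $\Omega_n$ as closed. Each annulus then contains a dual circuit with conditional probability at least $p$, and any such circuit prevents a crossing. So $g_{\Omega_n}\le(1-p)^{1/(20B)}$ for large $n$. For small $B$ this is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:strong}}

After multiplying $\delta$ by a constant, we may assume that $\RSW(p,\delta)$ holds and that all quads have diameter at most $\delta$. Nothing else about the embedding is used in this section. Unless stated otherwise, the constants $c,C,\alpha>0$ depend only on $p$.

\subsection{Standard consequences of the circuit estimate}
Let $r\ge\delta$. Consider an FK measure on a finite set of quads, in which some sets of vertices may be wired.

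\begin{enumerate}[label=(R\arabic*)]
\item \emph{Circuits.} Condition on the quads not contained in $\bA(\zeta,r)$. Suppose that the missing quads of the annulus can be added as open edges without changing the measure. Then an open circuit exists with probability at least $c$. Suppose instead that the annulus contains no wired vertex, and count the missing quads as closed. Then a dual circuit exists with probability at least $c$. Over all dyadic annuli between the radii $r$ and $R$, the probability of finding no circuit is at most $C(r/R)^\alpha$.

\item \emph{Mixing.} Suppose that $B(\zeta,2r)$ contains no wired vertex. Let $\cB$ be an increasing event that depends on the quads disjoint from this ball. Wiring vertices of $B(\zeta,r)$ multiplies the probability of $\cB$ by at most $C$. If $\cA$ is increasing and depends on the quads in $B(\zeta,r)$, then $\phi[\cA\cap\cB]\le C\phi[\cA]\phi[\cB]$. To see both facts, insert a dual circuit in $\bA(\zeta,r)$ at a constant cost, and condition on the innermost or the outermost one.

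\item \emph{Chains.} Circuits in $\bA(\zeta,r)$ and $\bA(\zeta',r)$ intersect if $|\zeta-\zeta'|=3r/2$. Take a curve of diameter at most $tr$ along which the first part of (R1) applies. By FKG, with probability at least $c(t)$, an open path in its $2r$-neighborhood comes within $4r$ of both endpoints.
\end{enumerate}

\subsection{An identity for boundary spins}
Consider a ferromagnetic Ising model with free boundary conditions on a graph drawn in a disc. Let the vertices $o,v_1,\dots,v_n$ lie on the boundary circle in this order, and put $m_j=\langle\sigma_o\sigma_{v_j}\rangle$. For $S\subset\{v_1,\dots,v_n\}$, let $\phi^S$ be the FK measure with $S$ wired. Define
\[
g(S)=\phi^S[o\leftrightarrow S],\qquad
\beta_k(S)=\phi^S\bigl[\text{no open path joins }S_{\le k}\text{ to }S_{>k}\bigr],
\]
where $S_{\le k}=S\cap\{v_1,\dots,v_k\}$ and $S_{>k}=S\setminus S_{\le k}$.

\begin{lemma}\label{lem:identity}
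We have
\[
g(S)=\sum_{v_j\in S}m_jb_j(S),\qquad\text{where }\ b_j(S)=\tfrac12\bigl(\beta_{j-1}(S)+\beta_j(S)\bigr).
\]
Moreover, $b_j(S)\le b_j(S')$ whenever $S'\subset S$.
\end{lemma}

\begin{proof}
The second claim follows from monotonicity. For the first, we may relabel so that $S=\{v_1,\dots,v_n\}$. By \cite{GBK}, boundary correlations are Pfaffians of two-point functions. Expanding along the row of $o$ gives, for $Q\subset\{1,\dots,n\}$ of odd size and $\sigma_Q=\prod_{i\in Q}\sigma_{v_i}$,
\[
\langle\sigma_o\sigma_Q\rangle=\sum_{j\in Q}(-1)^{|\{i\in Q\,:\,i<j\}|}\,m_j\,\langle\sigma_{Q\setminus\{j\}}\rangle .
\]
We sum over all such $Q$. Let $\pi_k$ be the probability that the spins are $-1$ on $S_{\le k}$ and $+1$ on $S_{>k}$.

On the left, $\sum_Q\sigma_Q$ equals $2^{n-1}\sigma_{v_1}$ if the spins on $S$ agree, and $0$ otherwise. So the left side sums to $2^n\pi_0\,g(S)$. On the right, odd correlations vanish, so the coefficient of $m_j$ is
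\[
\Bigl\langle\prod_{i<j}(1-\sigma_{v_i})\prod_{i>j}(1+\sigma_{v_i})\Bigr\rangle=2^{n-1}(\pi_{j-1}+\pi_j).
\]
Finally, $\pi_k/\pi_0=\beta_k(S)$ by the Edwards--Sokal coupling.
\end{proof}

\subsection{The first moment}
Fix the domain $\Omega$, and write $d(\zeta)=\dist(\zeta,\partial\Omega)$. The balls used below are assumed to be covered by the embedding.

\begin{proposition}\label{prop:moment}
There is a constant $M\ge10$ such that the following holds for all large $N$. Let $r=R/N\ge1000\delta$, and let $\zeta\in\Omega$ satisfy $R\le d(\zeta)\le2R$. Then there is a set $\Sigma$ of at most $CN^2$ points $v\in\Omega\cap B(\zeta,MR/2)$, with $r\le d(v)\le2r$ and mutual distances at least $10Mr$, such that
\[
\sum_{v\in\Sigma}\phi_\Omega[\cA_v]\ge cN^{\alpha/2}.
\]
Here $\cA_v$ is the event that an open path in $B(\zeta,MR)$ joins $B(\zeta,R/4)$ to $B(v,r/4)$.
\end{proposition}

\begin{proof}
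\emph{Step 1: an auxiliary graph.} Consider the quads that lie in $B(\zeta,MR)$ and are at distance at least $r$ from $\partial\Omega$. Take their edge-connected component containing $\zeta$, and fill its holes. This gives a domain $\Omega'\subset\Omega$. Its boundary vertices in $B(\zeta,MR/2)$ satisfy $r\le d\le2r$.

Let $\zeta_0$ be a point of $\partial\Omega'$ nearest to $\zeta$, so that $R/2\le|\zeta-\zeta_0|\le2R$. In $\Omega'$, contract the edges of all quads meeting $B(\zeta,R/32)$ to a single vertex $o$. Delete the other quads that meet the segment $[\zeta,\zeta_0]$. Then $o$ lies on the outer face. Let $S=\{v_1,\dots,v_n\}$ be the white vertices of $\partial\Omega'$, in order from $\zeta_0$. Lemma \ref{lem:identity} applies to this graph.

Under $\phi^S$, the quads outside $\Omega'$ may be counted as open. By (R1), (R3) and FKG, with probability at least $c_0$ there is an open circuit in $\bA(\zeta,3R)$, joined to $o$ along the ray opposite to $\zeta_0$. This circuit surrounds $\zeta_0$, so it cannot stay in the interior of $\Omega'$. Hence $g(S)\ge c_0$, with $c_0$ independent of $M$ and $N$.

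\emph{Step 2: discarding two parts of the boundary.} Put $\rho=\sqrt{rR}$, and let
\[
S_{\rm far}=S\setminus B(\zeta,MR/2),\qquad S_{\rm foot}=S\cap B(\zeta_0,4\rho).
\]
Dual circuits give $g(S_{\rm far})\le CM^{-\alpha}$ and $g(S_{\rm foot})\le CN^{-\alpha/2}$. We fix $M$, and then take $N$ large, so that both are at most $c_0/4$. By Lemma \ref{lem:identity}, each of these two sets contributes at most $c_0/4$ to the sum $\sum_jm_jb_j(S)=g(S)$.

Split the rest of $S$ into nonempty blocks $S_i$, using a square grid of mesh $r/200$. Then
\begin{equation}\label{eq:blocks}
\sum_i\sum_{v_j\in S_i}m_jb_j(S)\ge c_0/2 .
\end{equation}

\emph{Step 3: the gain.} Fix a block $S_i$ and a vertex $v\in S_i$. With $s=r/100$, we have $S_i\subset B(v,s)$. We claim that for $v_j\in S_i$ and $k\in\{j-1,j\}$,
\begin{equation}\label{eq:gain}
\beta_k(S)\le CN^{-\alpha/2}\beta_k(S_i).
\end{equation}
Let $\mathcal N$ be the decreasing event that no open path in $B(v,4s)$ joins $S_{\le k}$ to $S_{>k}$. If $\mathcal N$ occurs and there is a dual circuit in $\bA(v,2s)$, then the two parts of $S_i$ are not joined at all. By FKG and monotonicity,
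\[
\beta_k(S_i)\ge c\,\phi^{S_i}[\mathcal N]\ge c\,\phi^S[\mathcal N].
\]

Next, $v$ is no closer to $\zeta$ than $\zeta_0$ is, and $|v-\zeta_0|\ge4\rho$. So $v$ is at distance at least $2\rho$ from $[\zeta,\zeta_0]$, and $B(v,\rho)$ meets no deleted quad. Work under $\phi^S$, given $\mathcal N$, and count the quads outside $\Omega'$ as open. By (R1), there is an open circuit around $v$ between the radii $8s$ and $\rho$, except with probability $C(r/\rho)^\alpha=CN^{-\alpha/2}$.

Such a circuit separates $\zeta_0$ from the piece of $\partial\Omega'$ between $v_k$ and $v_{k+1}$. It therefore contains a cross-cut of $\Omega'$ that joins $S_{\le k}$ to $S_{>k}$. Thus $\beta_k(S)\le CN^{-\alpha/2}\phi^S[\mathcal N]$, and \eqref{eq:gain} follows.

\emph{Step 4: conclusion.} Combining \eqref{eq:blocks}, \eqref{eq:gain} and Lemma \ref{lem:identity} for each block gives $\sum_ig(S_i)\ge cN^{\alpha/2}$.

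The event $\{o\leftrightarrow S_i\}$ implies $\cA_v$. Restoring the missing quads of $\Omega$ only increases the probability of $\cA_v$. By (R2), removing the wirings of $o$ and $S_i$ costs a constant factor. So $g(S_i)\le C\phi_\Omega[\cA_v]$.

There are at most $CN^2$ blocks. The chosen vertices $v$ can be split into a bounded number of $10Mr$-separated families, and we keep the family with the largest sum.
\end{proof}

\subsection{Induction over scales}
Let $T$ be the set of white vertices of $\Omega$ with $d\le100\delta$. Under the additional hypotheses of Theorem \ref{thm:strong}, let $T$ instead be the set of white vertices of $\partial\Omega$. Let $\cT(\zeta,R)$ be the event that an open path in $B(\zeta,2MR)$ joins $B(\zeta,R/4)$ to $T$. Put $r_0=1000\delta$.

\begin{proposition}\label{prop:touch}
If $R\ge r_0$ and $\zeta\in\Omega$ satisfies $R\le d(\zeta)\le2R$, then $\phi_\Omega[\cT(\zeta,R)]\ge c$. For the second choice of $T$, the constant also depends on $n_0$ and $\theta_0$.
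\end{proposition}

\begin{proof}
We follow the scheme of \cite{DMT}. Let $q(R)$ be the infimum of this probability over all such $\zeta$. Let $r=R/N\ge r_0$, and take $\Sigma$ from Proposition \ref{prop:moment}.

For $v\in\Sigma$, let $\cE_v$ be the event that $\cT(v,r)$ occurs and $\bA(v,r/4)$ contains an open circuit. By FKG, $\phi_\Omega[\cE_v]\ge p\,q(r)$. The paths in $\cA_v$ and in $\cT(v,r)$ both cross this circuit, so $\cA_v\cap\cE_v\subset\cT(\zeta,R)$.

Let $t\le p\,q(r)$. Using independent coins, thin each $\cE_v$ to an event $\cE'_v$ of probability exactly $t$. By FKG, $\cA_v\cap\cE'_v$ has probability at least $t\,\phi_\Omega[\cA_v]$. By (R2), $\cE'_v\cap\cE'_{v'}$ has probability at most $Ct^2$ for $v\neq v'$. The Bonferroni inequality gives
\[
q(R)\ge t\,\bigl(cN^{\alpha/2}-CN^4t\bigr).
\]
Fix $N$ such that $cN^{\alpha/2}\ge2/p$. Let $t_0=1/(pCN^4)$ and $t=\min\{p\,q(r),t_0\}$. We obtain $q(R)\ge\min\{q(R/N),t_0\}$.

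It remains to bound $q$ from below on $[r_0,Nr_0]$. For the first choice of $T$, apply (R3) at scale $10\delta$ along the segment from $\zeta$ to a nearest boundary point, stopped at distance $30\delta$ from that point. For the second choice, open all quads of $\Omega$ that meet this segment. Their number is bounded, and each is open with conditional probability bounded from below.
\end{proof}

\subsection{Topological rectangles}
\begin{proof}[Proof of Theorem \ref{thm:strong}]
Let $\Gamma_1,\Gamma_2$ be the closures of the free arcs. Suppose a curve of diameter $\ell'<\ell/2$ joins them in $\Omega$. Every curve from $I$ to $J$ meets it, and so crosses a fixed annulus of radii $\ell'$ and $\ell/2$. Hence $L\ge\frac1{2\pi}\log\frac{\ell}{2\ell'}$. Every curve joining $\Gamma_1$ to $\Gamma_2$ therefore has diameter at least $10s$, where $s=e^{-2\pi L}\ell/20$.

Put $R=s/(100M)$. If $R<r_0$, then $\ell\le C(L)\delta$. In that case $I^{C\delta}$ and $J^{C\delta}$ intersect for $C$ large, and the last assertion follows by opening a bounded number of quads. So assume $R\ge r_0$.

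Take a cross-cut $\gamma_0$ from $I$ to $J$ of diameter at most $2\ell$. It splits $\Omega$ into two closed parts $\Omega_1\supset\Gamma_1$ and $\Omega_2\supset\Gamma_2$. For $i=1,2$, consider the closed sets
\[
\mathcal F_i=\{\varrho(\cdot,\Gamma_i)\le s\}\cup\{\zeta\in\Omega_i:\dist(\zeta,\gamma_0)\ge2s\}.
\]
They are disjoint, because $\Gamma_1$ and $\Gamma_2$ cannot be joined by a curve of diameter less than $10s$, and because a curve from $\Omega_1$ to $\Omega_2$ must meet $\gamma_0$. As $\mathcal F_i\supset\Gamma_i$, some curve $\gamma$ from $I$ to $J$ avoids both sets. It has diameter at most $3\ell$, and $\varrho(\cdot,\Gamma_i)>s$ along it.

Let $\zeta_1$ be the last point of $\gamma$ with $\varrho(\cdot,I)\le R$. Let $\zeta_2$ be the first later point with $\varrho(\cdot,J)\le R$. Between them $d\ge R$, and $d(\zeta_1)=d(\zeta_2)=R$. Consider the following increasing events:
\begin{itemize}
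\item $\cT(\zeta_1,R)$ and $\cT(\zeta_2,R)$;
\item open circuits in $\bA(\zeta_1,R/4)$ and $\bA(\zeta_2,R/4)$;
\item an open path from $B(\zeta_1,R/4)$ to $B(\zeta_2,R/4)$, given by (R3) along $\gamma$.
\end{itemize}
By Proposition \ref{prop:touch} and FKG, they all occur with probability at least $c(L)>0$. All balls used lie in the $\ell$-neighborhood of $\Omega$.

When these events occur, the endpoints in $T$ of the paths from $\cT(\zeta_1,R)$ and $\cT(\zeta_2,R)$ are connected. Join the first endpoint to a nearest boundary point by a segment. This produces a curve in $\Omega$ from $\zeta_1$ to $\partial\Omega$, of diameter less than $s$. It cannot end on $\Gamma_1\cup\Gamma_2$. It cannot end on $J$ either, since $s+R<\ell$. So it ends on $I$.

The first endpoint therefore belongs to $I^{100\delta}$, or to $I$ itself for the second choice of $T$. The same argument applies to the second endpoint and $J$.
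\end{proof}

\section{Explicit setups and optimality}

\subsection{Isoradial graphs and circle patterns}
For a tiling by rhombi of side $\delta$, the origami map takes two values that differ by $\delta$. For Lis' critical weights on a circle pattern \cite{Lis} with radii at most $\delta$, the quads are kites. The origami map is then constant on one color class and differs from that constant by a radius on the other. In both cases $\Lip(\frac12,2\delta)$ holds.

Theorems \ref{thm:four}, \ref{thm:iff}(i) and the first part of Theorem \ref{thm:strong} thus apply, with universal constants, to \emph{every} isoradial graph and \emph{every} such circle pattern. No condition is needed on the angles, the degrees or the smallest radius.

\subsection{The arcs themselves cannot be reached}
\begin{proof}[Proof of Proposition \ref{prop:example}]
We first note that series and parallel subdivisions can be performed inside a quad. By \eqref{eq:prop}, the values of a solution at the two corners of $v_1^\bullet$ are obtained from those at $v_0^\bullet$ by the matrix
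\[
\begin{pmatrix}\cosh2K_z&-\sinh2K_z\\-\sinh2K_z&\cosh2K_z\end{pmatrix}.
\]
These matrices form a one-parameter group. So $\cX$ extends when the edge is replaced by two parallel edges whose couplings sum to $K_z$. The matrices have determinant one, so they preserve $\Im[\overline{\cX(c_{00})}\cX(c_{01})]$, whose sign gives the orientation of the quad. The two new quads are therefore positively oriented. Their boundaries add up to the old boundary, so they tile the old quad.

By duality, the same holds for two edges in series. Hence an edge can be replaced by any series-parallel network with the same effective coupling.

Start from the critical square lattice, with coupling $K_c$ and quads of side $\delta/100$. After any such replacements, $\cQ$ has oscillation at most $\delta/10$, so $\Lip(\frac12,\delta)$ holds.

Consider a binary tree of depth $n$ whose couplings satisfy $\tanh K=\frac12$. Let $k_n$ be the effective coupling between its root and its wired leaves. Then $k_1=\log3>1$, and
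\[
k_{n+1}=2\operatorname{artanh}\bigl(\tfrac12\tanh k_n\bigr)\ge\tanh k_n\ge k_n(1+k_n^2)^{-1/2}.
\]
So $k_n\ge n^{-1/2}$. With free boundary conditions, the FK model on this tree is Bernoulli percolation with parameter $\frac12$. The probability $s_n$ that the root is connected to a leaf satisfies $s_{n+1}=s_n-s_n^2/4$, so $s_n\le4/n$.

Take a row of vertical edges $vv'$ along the top side of the unit square, with $v$ below $v'$. Replace each of them by $\lfloor K_c\sqrt n\rfloor+1$ such trees rooted at $v$, with every leaf joined to $v'$ by an edge of coupling $K'$. This network is series-parallel. As $K'$ goes from $0$ to $\infty$, its effective coupling increases from $0$ to a value above $K_c$. We choose $K'$ so that it equals $K_c$.

Let $J$ be the path of $\Lambda$ that passes alternately through the leaves and the faces between them. Let $\Omega$ approximate the unit square, with top arc $J$ and bottom arc $I$. The only white vertices of $J$ are leaves. In $\Omega$, each tree is attached to the rest of the graph only at its root. There are $O(\delta^{-1}\sqrt n)$ trees, so
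\[
\phi_\Omega[I\leftrightarrow J]\le C\delta^{-1}\sqrt n\,s_n\le C'\delta^{-1}n^{-1/2}.
\]
This is less than $\varepsilon$ for large $n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AABK} O. Aichholzer, F. Aurenhammer, P. Brass, H. Krasser, \emph{Pseudotriangulations from surfaces and a novel type of edge flip}, SIAM J. Comput. 32 (2003), 1621--1653.
\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.
\bibitem{BCLR} M. Basok, D. Chelkak, B. Laslier, M. Russkikh, \emph{Harmonic functions on Tutte embeddings and linearized Monge--Amp\`ere equation}, arXiv:2511.06587.
\bibitem{ChICM} D. Chelkak, \emph{Planar Ising model at criticality: state-of-the-art and perspectives}, Proc. ICM 2018, Vol. IV, 2801--2828.
\bibitem{Che20} D. Chelkak, \emph{Ising model and s-embeddings of planar graphs}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024), 1271--1346.
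\bibitem{CDH} D. Chelkak, H. Duminil-Copin, C. Hongler, \emph{Crossing probabilities in topological rectangles for the critical planar FK-Ising model}, Electron. J. Probab. 21 (2016), no. 5.
\bibitem{CLR} D. Chelkak, B. Laslier, M. Russkikh, \emph{Dimer model and holomorphic functions on t-embeddings of planar graphs}, Proc. Lond. Math. Soc. 126 (2023), 1656--1739.
\bibitem{ChSmi} D. Chelkak, S. Smirnov, \emph{Universality in the 2D Ising model and conformal invariance of fermionic observables}, Invent. Math. 189 (2012), 515--580.
\bibitem{CW} D. Chelkak, Y. Wei, \emph{Strong RSW estimates for the FK-Ising model on s-embeddings}, arXiv:2610.11990.
\bibitem{DGP} H. Duminil-Copin, C. Garban, G. Pete, \emph{The near-critical planar FK-Ising model}, Comm. Math. Phys. 326 (2014), 1--35.
\bibitem{DHN} H. Duminil-Copin, C. Hongler, P. Nolin, \emph{Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model}, Comm. Pure Appl. Math. 64 (2011), 1165--1198.
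\bibitem{DMT} H. Duminil-Copin, I. Manolescu, V. Tassion, \emph{Planar random-cluster model: fractal properties of the critical phase}, Probab. Theory Related Fields 181 (2021), 401--449.
\bibitem{Gri} G. Grimmett, \emph{The random-cluster model}, Springer, 2006.
\bibitem{GBK} J. Groeneveld, R. J. Boel, P. W. Kasteleyn, \emph{Correlation-function identities for general planar Ising systems}, Physica A 93 (1978), 138--154.
\bibitem{Lis} M. Lis, \emph{Circle patterns and critical Ising models}, Comm. Math. Phys. 370 (2019), 507--530.
\bibitem{Mah23} R. Mahfouf, \emph{Crossing estimates for the Ising model on general s-embeddings}, arXiv:2309.08470.
\bibitem{Rado} T. Rad\'o, \emph{Geometrische Betrachtungen \"uber zweidimensionale regul\"are Variationsprobleme}, Acta Sci. Math. (Szeged) 2 (1926), 228--253.
\bibitem{RSS} G. Rote, F. Santos, I. Streinu, \emph{Expansive motions and the polytope of pointed pseudo-triangulations}, in: Discrete and Computational Geometry, Springer, 2003, 699--736.
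\end{thebibliography}

\end{document}
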